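\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\fp{\mathfrak{p}}\def\fq{\mathfrak{q}}\def\fr{\mathfrak{r}}
\def\fa{\mathfrak{a}}\def\fb{\mathfrak{b}}\def\fm{\mathfrak{m}}
\def\cO{\mathcal{O}}\def\cS{\mathcal{S}}\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cD{\mathcal{D}}\def\cM{\mathcal{M}}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\A{\mathbb{A}}
\def\T{\mathbb{T}}\def\G{\mathbb{G}}
\def\one{\mathbf{1}}\def\bd{\mathbf{d}}\def\bh{\mathbf{h}}
\def\ba{\mathbf{a}}\def\bc{\mathbf{c}}\def\N{\mathrm{N}}
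\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\GL}{GL}

\title{On the Exact Formula for Brumer--Stark Units\\ and Rubin--Stark Elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the three formulas of Dasgupta and Dasgupta--Spie\ss\ give the Brumer--Stark unit exactly, at every split prime of every totally real field. This is the rank one case of a formula for Rubin--Stark elements, which we prove for any finite set of split primes.
\end{abstract}

\tableofcontents

\section{Introduction}

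This paper proves the formulas for Brumer--Stark units conjectured by Dasgupta in \cite{Das} and by Dasgupta and Spie\ss\ in \cite{DS1} and \cite{DS2}. Dasgupta, Honnor and Spie\ss\ \cite{DHS} showed that the three formulas agree with one another. We show that they agree with the Brumer--Stark unit, with no hypothesis on the split prime, and we prove the analogous formula in every rank.

We keep the setting of \cite{DHS}. Thus $F$ is a totally real field of degree $n$, and $H/F$ is a finite abelian extension with group $G$ that contains a CM extension of $F$. The finite set of places $R$ contains the set $R_\infty$ of real places and the ramified primes. The prime $\fp\notin R$ splits completely in $H$, and $\mathfrak P$ is a prime above it. We take $T=\{\lambda\}$, where $\ell=\N\lambda$ is a prime number, $\ell\ge n+2$, and no prime of $R\cup\{\fp\}$ divides $\ell$. Let
\[ \Theta_{R,T}=\sum_{\sigma\in G}\zeta_{R,T}(\sigma,0)\sigma^{-1}\in\Z[G] \]
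be the value at $s=0$ of $(1-\ell^{1-s}\sigma_\lambda^{-1})\prod_{v\notin R}(1-\N v^{-s}\sigma_v^{-1})^{-1}$.

The \textbf{Brumer--Stark unit} (see \cite{DK1}, \cite{DKSW}) is the element $u_T\in H^*$ that has absolute value $1$ at all places not above $\fp$, is congruent to $1$ modulo $\lambda$, and satisfies $\ord_{\mathfrak P}(u_T^\sigma)=\zeta_{R,T}(\sigma,0)$. Using $H\subset H_{\mathfrak P}=F_\fp$, put
\[ u_\fp=\sum_{\sigma\in G}u_T^\sigma\otimes\sigma^{-1}\in F_\fp^*\otimes\Z[G]. \]
Let $u_1,u_2,u_3\in F_\fp^*\otimes\Z[G]$ be the elements of \cite{Das}, \cite{DS1} and \cite{DS2}, normalized as in \cite{DHS}. The first is a multiplicative integral against Shintani zeta values. The other two are cap products with the Eisenstein cocycle.

\begin{conjecture}[Dasgupta, Dasgupta--Spie\ss]\label{conj}
Each of $u_1$, $u_2$ and $u_3$ equals $u_\fp$.
\end{conjecture}

Our first result is that this is true.

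\begin{theorem}\label{t:one}
For all $F$, $H$, $R$, $\fp$ and $\lambda$ as above,
\[ u_1=u_2=u_3=u_\fp\quad\text{in } F_\fp^*\otimes\Z[G]. \]
\end{theorem}

The first two equalities are the main theorem of \cite{DHS}; what we prove is $u_2=u_\fp$. The strongest earlier result is the following. Dasgupta and Kakde obtained it up to a root of unity, and Honnor removed the root of unity.

\begin{theorem}[\cite{DK2}, \cite{Hon}]\label{t:old}
Conjecture \ref{conj} holds if the rational prime $p$ below $\fp$ is odd and $H\cap F(\mu_{p^\infty})$ is totally real.
\end{theorem}

Those proofs apply the integral Gross--Stark conjecture after adding to $R$ auxiliary primes that split in $F(\mu_{p^m})$ and whose Frobenius in $H$ is a complex conjugation. When $H\cap F(\mu_{p^\infty})$ is not totally real and $m$ is large, there are no such primes. Our argument is of a different kind and does not use Theorem \ref{t:old}.

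To state the result in higher rank, replace $\fp$ by a set $V=\{\fp_1,\dots,\fp_r\}$ of primes outside $R$ that split completely in $H$ and do not divide $\ell$. Fix primes $\mathfrak P_i$ above them. Let $U$ be the group of $(R\cup V)$-units of $H$ that are congruent to $1$ modulo $\lambda$; it is torsion free. Rubin's lattice $\bigcap^rU$ consists of the $x\in\Q\otimes\bigwedge_{\Z[G]}^rU$ with $(f_1\wedge\dots\wedge f_r)(x)\in\Z[G]$ for all $f_i\in\Hom_G(U,\Z[G])$. Continuous homomorphisms $c_i\colon F_{\fp_i}^*\to\Z/m$ give maps
\[ \bc_i\colon U\to(\Z/m)[G],\qquad \bc_i(u)=\sum_{\sigma\in G}c_i(u^\sigma)\sigma^{-1}. \]
These lift to $\Hom_G(U,\Z[G])$, and so define $\bc=\bc_1\wedge\dots\wedge\bc_r\colon\bigcap^rU\to(\Z/m)[G]$.

In the same way the valuations define $\mathbf{ord}\colon\Q\otimes\bigwedge^rU\to\Q[G]$. Let $e_R\in\Q[G]$ be the idempotent of the characters that are nontrivial on the decomposition group of every place in $R$. Then $\mathbf{ord}$ is an isomorphism on $e_R$-components, and $\Theta_{R,T}\in e_R\Q[G]$. The \textbf{Rubin--Stark element} \cite{Rub} is the element $\epsilon$ with $e_R\epsilon=\epsilon$ and $\mathbf{ord}(\epsilon)=\Theta_{R,T}$.

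On the analytic side, the cap product that defines $u_2$, taken with $r$ classes $c_1,\dots,c_r$ in place of one, gives an element $\Theta(c_1,\dots,c_r)\in(\Z/m)[G]$. We recall it in Definition \ref{d:theta}.

\begin{theorem}\label{t:main}
We have $\epsilon\in\bigcap^rU$. For every $m\ge1$ and all continuous homomorphisms $c_i\colon F_{\fp_i}^*\to\Z/m$,
\[ \Theta(c_1,\dots,c_r)=\bc(\epsilon)\quad\text{in }(\Z/m)[G]. \]
\end{theorem}

When $r=1$ we have $\epsilon=u_T$ and $\Theta(c_1)=(c_1\otimes1)(u_2)$. The maps $c_1$ separate the points of $F_\fp^*$, so Theorem \ref{t:main} implies Theorem \ref{t:one}.

\begin{remark}
For CM fields $H$ the integrality of $\epsilon$ is known \cite{DKS}; the new assertion is the formula. A higher rank formula of this kind was conjectured by Hirose \cite{Hir} in his language of Shintani data. We work with the cocycle of \cite{DS1}, and we do not treat split archimedean places.
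\end{remark}

Here is an outline of the proof, for $m$ a power of a prime $p$. In \S\ref{s:const} we show that $\Theta(c_1,\dots,c_r)$, divided by its archimedean Euler factors, is the constant term of a Hilbert modular form modulo $m$ whose other coefficients are elementary. The form comes from the coherent cohomology of the universal abelian scheme. In \S\ref{s:det} we define a polynomial in traces that vanishes on irreducible two-dimensional representations and is an ordinary determinant on reducible ones. In \S\ref{s:hecke} we combine it with the strong Brumer--Stark theorem of \cite{DKSW} and \cite{DKS}. The result is a Hecke operator $\mathbf t$ such that the constant term of a form $g$ is congruent to the first coefficient of $\mathbf tg$. This expresses $\Theta(c_1,\dots,c_r)$ through relations among decomposition groups. In \S\ref{s:proof} class field theory turns these relations into global units. As in \cite{DHS}, the case $R=R_\infty$ needs a further argument.

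Several ideas are borrowed. Recovering a constant term from the other coefficients is the method of Siegel, Serre and Deligne--Ribet \cite{DR}. Darmon, Pozzi and Vonk \cite{DPV} found the logarithm of a Brumer--Stark unit over a real quadratic field in the constant term of a $p$-adic modular form. Our coherent class is a variant of those of Kings--Sprang \cite{KS} and Bergeron--Charollois--Garc\'ia \cite{BCG}, and we compute it by lifting through a resolution, as Sharifi and Venkatesh do in \cite{SV}. The lemmas of \S\ref{s:det} play the role of the residually indistinguishable Ribet lemma of \cite{DKSW}.

\section{Preliminaries for the cohomological formula}

\subsection{Notation}

We write $\cO$ for the ring of integers of $F$, $\A$ for its finite adeles, and $\varpi_v$ for a uniformizer of $\cO_v$. A subscript $+$ denotes totally positive elements, $F^\ell$ is the group of elements prime to $\ell$, and $\sgn(x)$ is the sign of the norm of $x$. We order the real places, call the first one $\infty_1$, and write $\tau_v\in G$ for the complex conjugation at $v\in R_\infty$. Reciprocity maps send uniformizers to arithmetic Frobenius elements, and $\psi\colon\A^*\to G$ is the reciprocity map of $H/F$.

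The locally constant functions $Y\to\Lambda$ of compact support form the group $C_c(Y,\Lambda)$. A function of some of the components of an adele is extended to $\A$ by taking $\one_{\cO_v}$ at the other primes.

\subsection{The Eisenstein cocycle}

Let $\cF_\lambda$ be the group of functions $\cO/\lambda\to\Z$ whose values sum to $0$. We view them as functions on $F\otimes\Q_\ell$ supported on $\cO\otimes\Z_\ell$. An example is $\phi_\lambda=\one_{\cO}-\ell\,\one_\lambda$.

For $\bd=(d_1,\dots,d_n)\in F^n$, let $\delta(\bd)\in\{0,\pm1\}$ be the sign of its determinant in $F\otimes\R=\R^n$, and let $C(\bd)$ be the open cone that it spans. Let $\overline C(\bd)$ be the set of $y$ with $y+(h,0,\dots,0)\in C(\bd)$ for all small $h>0$. For $d_i\in F^\ell$ positive at $\infty_1$, and a Schwartz function $\Phi\colon\A\to\Z$ whose component at $\ell$ lies in $\cF_\lambda$, put
\begin{equation}\label{e:eis}
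\Eis(\bd)(\Phi)=\delta(\bd)\sum_{y\in F\cap\overline C(\bd)}\Phi(y).
\end{equation}
This is an Abel sum: the generating series $\sum\Phi(y)z^y$ is a rational function that is regular at $z=1$, and we take its value there. We use the following facts (see \cite{CN}, \cite{Das}, \cite{CDG}, \cite{DS1}).
\begin{itemize}
\item The value lies in $\Z[1/\ell]$, and in $\Z$ if the component at $\ell$ is $\phi_\lambda$. For totally positive $d_i$ it is the value at $s=0$ of the Shintani zeta function.
\item The map $\bd\mapsto\delta(\bd)\one_{\overline C(\bd)}$ is a homogeneous $(n-1)$-cocycle, twisted by $\sgn$, on the elements that are positive at $\infty_1$. Hence so is $\Eis$. On $F_+^\ell$, and with $\phi_\lambda$ at $\ell$, it is the cocycle that defines $u_2$.
\item On the suitably oriented fundamental class of $\cO_+^*$, the cocycle $\delta\one_{\overline C}$ gives a signed fundamental domain for $\cO^*_+$ acting on $\R_+^n$ (see also \cite{DF}).
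\end{itemize}

\subsection{The formula}

Let $\Lambda$ be a commutative $\Z[G]$-algebra of finite cardinality. A \textbf{crossed homomorphism} is a locally constant map $c\colon F_v^*\to\Lambda$ with $c(ab)=c(a)+\psi(a)c(b)$. Let $F_v^*$ act on functions by $(a\phi)(y)=\psi(a)\phi(a^{-1}y)$. Following Spie\ss\ \cite{Sp}, define a $1$-cocycle with values in $C_c(F_v,\Lambda)$ by
\[ z_c(a)=(1-a)(c\,\one_{\cO_v})=c(a)\one_{a\cO_v}+c\cdot(\one_{\cO_v}-\one_{a\cO_v}). \]
For $v\in R$ let $c_v^0=\psi-1$. For $v\notin R$ let $c_v^0$ be the crossed homomorphism that vanishes on $\cO_v^*$ and has $c_v^0(\varpi_v)=\psi(\varpi_v)$. For $v\in V$ this is the valuation. A \textbf{system} is a family $c=(c_v)$ of crossed homomorphisms with $c_v=c_v^0$ for $v\notin V$. It amounts to $r$ homomorphisms $c_i\colon F_{\fp_i}^*\to\Lambda$.

Let $S$ be a finite set of primes not dividing $\ell$ that contains $V$ and the primes in $R$, and generates the narrow class group. Put $F_S=\prod_{v\in S}F_v$, and let $\psi_S$ be the restriction of $\psi$ to $F_S^*$. Let $\Gamma$ be the group of $S$-units. Then $\Gamma/\Gamma_+=\{\pm1\}^n$, and for $\gamma\in\Gamma$ the element $\psi_S(\gamma)$ is the product of the $\tau_v$ over the places where $\gamma$ is negative.

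For $Y\subset S$, let $\mathcal I^Y$ be the group of ideals prime to $Y$ and $\ell$. Let $\vartheta^Y\in H_{n-1+|Y|}(F_+^\ell,\Z[\mathcal I^Y])$ be the sum, over the orbits, of the fundamental class of the stabilizer. Thus $\vartheta^S$ corresponds to the fundamental class $[\Gamma_+]$. The cocycle $z_v^0(a)=\one_{\cO_v}-\one_{a\cO_v}$ generates $H^1(F_v^*/\cO_v^*,\Z[F_v^*/\cO_v^*])$, so Poincar\'e duality gives $z_v^0\cap\vartheta^Y=\pm\vartheta^{Y-\{v\}}$. We orient $\Gamma_+$ so that $(\bigcup_{v\in S}z_v^0)\cap\vartheta^S=\vartheta^\emptyset$.

\begin{definition}\label{d:theta}
For a system $c$, put
\[ Z_+(c)=\Big(\bigcup_{v\in S}z_{c_v}\Big)\cap[\Gamma_+]\in H_{n-1}(\Gamma_+,C_c(F_S,\Lambda)),\qquad \Theta(c)=\Eis(Z_+(c)\otimes\phi_\lambda)\in\Lambda. \]
\end{definition}

\begin{lemma}\label{l:compare}
The element $\Theta(c)$ does not depend on $S$, and $\Theta(c^0)=\Theta_{R,T}$. If $r=1$, then $\Theta(c_1)=(c_1\otimes1)(u_2)$.
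\end{lemma}

\begin{proof}
For $v\in R$, the class of $z_{c_v^0}$ is the image of $z_v^0$ under multiplication by $\psi$. For $v\notin R$ it is the image under $\one_{a\cO_v^*}\mapsto\psi(a)\one_{a\cO_v}$. These are the local components of multiplication by the reciprocity map followed by the map $\Delta$ of \cite[\S5.1]{DHS}. Capping with the $z_v^0$ for $v\in S-V$ therefore gives, in the notation of \cite[\S5]{DHS},
\[ \Theta(c)=\Eis\cap\,\Delta_*\big((z_{c_1}\cup\dots\cup z_{c_r})\cap(\psi\cap\vartheta^V)\big), \]
with $\vartheta^V$ oriented by the same rule. This does not involve $S$, and for $r=1$ it is the definition of $u_2$. For $c=c^0$ we can remove the primes of $V$ as well, and the signed fundamental domain gives $\Theta_{R,T}$. The orientation agrees with that of \cite{DHS}, since $\ord_\fp(u_2)=\Theta_{R,T}$.
\end{proof}

More generally, let $f$ be a $\Gamma_+$-invariant Schwartz function of the components outside $S$ whose component at $\ell$ lies in $\cF_\lambda$. Assume that $\ell\in\Lambda^*$ if this component is not $\phi_\lambda$. Put $\Xi(f)=\Eis(Z_+(c)\otimes f)$. The group $F_S^*$ acts trivially on its own cohomology, so it fixes $Z_+(c)$. Hence, for $a\in F^\ell$ positive at $\infty_1$,
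\begin{equation}\label{e:equiv}
\Xi(f(a^{-1}\,\cdot\,))=\sgn(a)\psi_S(a)\,\Xi(f).
\end{equation}
If $a$ is a totally positive generator of a prime $\fq$ in the ring of $S$-integers, the factor is $\sigma_\fq^{-1}$.

\subsection{Transferring to the full group of $S$-units}\label{s:full}

Suppose that $R$ contains a finite prime $v_0$. Let $\cS=C_c(F_{v_0}^*\times F_{S-\{v_0\}},\Lambda)$. We write $\cS(\psi)$ or $\cS(\sgn)$ according to the character by which the action of $\Gamma$ is twisted.

If $W\subset\cO_{v_0}^*$ is a small open subgroup, then $\Gamma\cap W$ is free abelian of rank $n-2+|S|$. Summing its fundamental class over the $\Gamma$-orbits in $F_{v_0}^*/W$ gives $\vartheta\in H_{n-2+|S|}(\Gamma,C_c(F_{v_0}^*,\Z))$. Define
\[ Z(c)=\psi|_{F_{v_0}^*}\cdot\Big(\Big(\bigcup_{v\ne v_0}z_{c_v}\Big)\cap\vartheta\Big)\in H_{n-1}(\Gamma,\cS(\psi)). \]
With the appropriate orientation, its transfer $\res Z(c)$ to $\Gamma_+$ is given by the formula for $Z_+(c)$, with $z_{c_{v_0}}$ represented by $\psi z_{v_0}^0$.

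Let $f\colon F_{v_0}^*\to\cF_\lambda$ be locally constant and $\Gamma_+$-equivariant. Multiplication by $f$ is a $\Gamma_+$-map $\cS(\psi)\to\cS(\sgn)\otimes\cF_\lambda$, and the projection formula gives
\begin{equation}\label{e:norm}
\cor(f\cdot\res Z(c))=(\N f)\cdot Z(c),\qquad \N f=\sum_{\gamma\in\Gamma/\Gamma_+}\sgn(\gamma)\psi_S(\gamma)\,\gamma f.
\end{equation}
For example, $\N\phi_\lambda=\prod_{v\mid\infty}(1-\tau_v)\phi_\lambda$. We call $\Lambda$ \textbf{odd} if every $\tau_v$ equals $-1$ in $\Lambda$. In that case $\cS(\psi)=\cS(\sgn)$.

\section{The formula as a constant term}\label{s:const}

In this section $p\ne\ell$ is a prime that is nilpotent in $\Lambda$, the set $S$ contains the primes above $p$, and $R$ contains a finite prime $v_0$. We fix an isomorphism $\overline\Q_p\cong\mathbb C$.

An adelic Hilbert modular form $g$ of parallel even weight $k$ is the same as a family of classical forms
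\[ g_y=a_0(y,g)+\sum_{\nu\in F_+}a(\nu y,g)q^\nu,\qquad y\in\A^*, \]
in which $a_0$ is invariant under $F_+$, and $a_0$ and $a$ are invariant under an open subgroup of $\A^*$. Let $\mathrm w_\lambda$ be the Weyl element at $\lambda$. We call $g$ \textbf{smoothed} if it has level $\Gamma_0(\lambda)$ at $\lambda$ and its constant term, as a function on $\GL_2(\A)$, vanishes at $d\,\mathrm w_\lambda$ for every diagonal matrix $d$.

Given a system $c$, put $w_v=c_v$ for $v\in S-\{v_0\}$, and $w_v=1+c_v$ for all other primes. Then
\begin{equation}\label{e:w}
w_{v_0}=\psi,\qquad w_v(xy)-w_v(y)=c_v(x)\psi(y).
\end{equation}

\begin{theorem}\label{t:mod}
There is a homomorphism $\cE\colon H_{n-1}(\Gamma,\cS(\sgn)\otimes\cF_\lambda)\to\Lambda$, natural for additive maps of $\Lambda$, with the following properties.
\begin{enumerate}
\item[(a)] On the homology of $\Gamma_+$ we have $\cE\circ\cor=\Eis$.
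\item[(b)] Let $\Lambda$ be odd, let $c$ be a system, and put $\cE(c)=\cE(Z(c)\otimes\phi_\lambda)$. Let $\widetilde\Lambda\to\Lambda$ be a surjection from a finite free $\Z_p$-module. Then there is a smoothed form $g$ of even weight $k\ge4$, with coefficients in $\widetilde\Lambda$, such that in $\Lambda$
\[ a_0(1,g)=\cE(c),\qquad a(y,g)=\prod_vw_v(y_v)\quad\text{for all integral $y$ prime to $\lambda$.} \]
\end{enumerate}
\end{theorem}

\subsection{A coherent class}

Let $\G=\Hom(\cO,\G_m)$, with characters $z^x$, and let $\widehat\cO=\prod_{v\in S}\cO_v$. A \textbf{test object} over a $\Lambda$-algebra $B$ is an abelian scheme $A/B$ of dimension $n$ with an action of $\cO$, together with $\cO$-linear maps
\[ \iota\colon\G[S^\infty]\hookrightarrow A,\qquad \jmath\colon F_S/\widehat\cO\xrightarrow{\ \sim\ }A[S^\infty]/\operatorname{im}\iota,\qquad \jmath_\lambda\colon\cO/\lambda\hookrightarrow A. \]
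Let $Q$ be the image of $\jmath_\lambda$. Write $(+P)$ for translation by $P$, and put $\pr=1-\ell^{-1}\sum_{P\in Q}(+P)^*$.

Let $D$ run over the closed sets $Q+D'$, where $D'$ is a finite subscheme of $A[S^\infty]$ lying over elements $y\in F_S/\widehat\cO$ with $y_{v_0}\ne0$. These sets miss $Q$. Take the direct limit over $D$ of the Godement complexes computing $H^*(A-D,\cO_A)$, and then invert the pullbacks $\gamma^*$ for $\gamma\in\Gamma\cap\cO$. This gives a complex $\mathcal K$ of $\Gamma$-modules, on which $\gamma^{-1}$ acts by $\gamma^*$. Let $\mathcal H$ be the same limit of the groups $H_D^n(A,\cO_A)$.

Translations act trivially on $H^*(A,\cO_A)$, so $\pr$ kills it. The local cohomology along $D$ lies in degree $n$. Hence $\pr\mathcal K$ has cohomology only in degree $n-1$, where it is $\pr\mathcal H$. Pullback along the zero section is $\Gamma$-invariant, and induces
\begin{equation}\label{e:kr}
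H_{n-1}(\Gamma,\pr\mathcal H)=\mathbb H_0(\Gamma,\pr\mathcal K)\longrightarrow B.
\end{equation}

We next produce elements of $\pr\mathcal H$. Let $\varphi\colon\cO\to\Lambda$ be periodic, with linearly independent periods $x_1,\dots,x_n$. The sum of $\varphi(x)z^x$ over the closed cone spanned by the $x_i$ is a rational function with denominator $\prod(1-z^{x_i})$. Let $[\varphi]$ be $\delta(x_1,\dots,x_n)$ times its \v Cech class in the $n$th local cohomology of $\G$. The residue of $z^{-x}[\varphi]\,dz/z$ is $\varphi(x)$, up to a fixed sign, and these residues determine the class. So $[\varphi]$ is independent of the $x_i$, it is supported on $\G[\mathfrak n]$ if $\varphi$ is periodic modulo $\mathfrak n$, and
\begin{equation}\label{e:bracket}
\gamma^*[\varphi]=\sgn(\gamma)[\varphi(\gamma^{-1}\,\cdot\,)],\qquad (+\zeta)^*[\varphi]=[x\mapsto\zeta^x\varphi(x)]
\end{equation}
for torsion points $\zeta$. As $p$ is nilpotent, $\iota$ identifies the formal completions of $\G$ and $A$ along $\G[\mathfrak n]$, for $\mathfrak n$ supported on $S$. We use it to view $[\varphi]$ as a class on $A$.

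After a faithfully flat extension of $B$, lift $\jmath$ to an $\cO$-linear map $\tilde\jmath$ into $A$. Let $\Phi(x,y)\in C_c(F_S^2,\Lambda)$ vanish where $y_{v_0}=0$. If $\Phi$ is supported on $x\in\widehat\cO$ and is $\widehat\cO$-periodic in $y$, put
\[ \xi(\Phi\otimes f)=\sum_{y\in F_S/\widehat\cO}\ \sum_{u\in\cO/\lambda}f(u)\,\big(+\tilde\jmath(y)+\jmath_\lambda(u)\big)^*[\Phi(\cdot,y)]\in\pr\mathcal H\qquad(f\in\cF_\lambda). \]
By (\ref{e:bracket}), $\xi$ extends uniquely to all $\Phi$ as a $\Gamma$-map, for the action $(\gamma\Phi)(x,y)=\sgn(\gamma)\Phi(\gamma x,\gamma^{-1}y)$.

If $\Phi$ is supported on $xy\in\widehat\cO$, then $\xi(\Phi\otimes f)$ does not depend on $\tilde\jmath$. Indeed, another lift changes $\tilde\jmath(y)$ by a point $\zeta$ killed by the annihilator of $y$, and then $\zeta^x=1$ on the support of $\Phi(\cdot,y)$.

Finally, for $\phi=\bigotimes\phi_v\in\cS$ define $\tilde\phi=\bigotimes\tilde\phi_v\in C_c(F_S^2,\Lambda)$ by
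\begin{equation}\label{e:tilde}
\tilde\phi_{v_0}(x,y)=\one_{\cO_{v_0}}(xy)\,\phi_{v_0}(y),\qquad \tilde\phi_v(x,y)=\one_{\cO_v}(xy)\big(\phi_v(y)-\phi_v(1/x)\big)\quad(v\ne v_0),
\end{equation}
where $\phi_v(1/0)=0$. The support of $\tilde\phi_v$ is compact because, when $xy\in\cO_v$ and one of $x,y$ is large, $y$ and $1/x$ are both small or both large. The map $\phi\mapsto\tilde\phi$ is equivariant, and $\tilde\phi(0,y)=\phi(y)$.

Given $Z\in H_{n-1}(\Gamma,\cS(\sgn)\otimes\cF_\lambda)$, apply $\phi\mapsto\tilde\phi$, then $\xi$, then (\ref{e:kr}). By descent we obtain
\[ f_Z(A,\iota,\jmath,\jmath_\lambda)\in B, \]
and this commutes with base change.

\subsection{Explicit expression at the cusps}

By a \textbf{cusp} we mean a Tate object $\Hom(\fa,\G_m)/q^{\fb}$, where $\fa$ and $\fb$ are fractional ideals and $\iota,\jmath$ come from trivializations of $\fa$ and $\fb$ at $S$. We require either $Q=q^{\lambda^{-1}\fb}$ (\textbf{type I}) or $Q=\Hom(\fa/\lambda\fa,\G_m)$ (\textbf{type II}). For $b\in F_S^*$, the \textbf{standard cusp} attached to $b$ has $\fa=b^{-1}\cO$, trivialized by $x\mapsto bx$, and $\fb=\lambda$, with $\jmath(y)=q^y$ and $\jmath_\lambda(u)=q^u$.

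At a cusp, the class $\xi(\tilde\phi\otimes f)$ is $\sum_y(+q^y)^*[\Phi(\cdot,y)]$ for a Schwartz function $\Phi$ on $\A^2$. At a standard cusp, $\Phi(x,y)=\tilde\phi(bx,y)f(y)$. At a cusp of type II, (\ref{e:bracket}) and $\sum f(u)=0$ show that $\Phi(x,y)=0$ when $x\in\lambda\fa\cO_\lambda$.

Fix $a\in F_+$ and write $\langle x,y\rangle=\Tr(axy)$. Specialize by $q^\nu\mapsto t^{\Tr(a\nu)}$ to the Artinian ring $B$ of Puiseux series in $t$ over $\Lambda[\mu_\ell]$. Each $d\in F^*$ determines a one-dimensional subtorus that meets the period lattice in a group of rank one. By functoriality of Mumford's construction it determines a homomorphism $E_d\to A$ from a Tate curve.

We call $d$ \textbf{good} if the image of $E_d$ contains $Q$. In type I this means that a rational multiple of $d$ lies in $\lambda^{-1}\fb-\fb$. In type II it means that $x\in\fa$ and $\langle x,d\rangle=0$ imply $x\in\lambda\fa$. Both are nonempty, $\ell$-adically open, $\Gamma$-stable conditions, and at a standard cusp all of $F^\ell$ is good. Tuples of good elements form a free resolution of $\Z$ over $\Gamma$, which we use to write cycles.

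For each $\varepsilon\in\{\pm1\}^n$ fix $\gamma_\varepsilon\in\Gamma$ with signs $\varepsilon$, taking $1$ for the trivial signs. A cycle $\sum\bd\otimes\phi\otimes f$ is in \textbf{general position} if, in each term, no $y\in F$ with $\Phi(\cdot,y)\neq0$ lies in the span of fewer than $n$ of the vectors $\gamma_\varepsilon d_i$.

\begin{lemma}\label{l:gp}
At a given cusp, every class in $H_{n-1}(\Gamma,\cS(\sgn)\otimes\cF_\lambda)$ has a representative in general position. The same holds for $\Gamma_+$, with all $d_i\in F_+^\ell$ if the cusp is standard.
\end{lemma}

\begin{proof}
Let $\Gamma'$ be the group in question, let $q_0$ be the prime below $v_0$, and let $W=1+v_0^j\cO_{v_0}$. For large $j$ the class comes from functions that are $W$-invariant in $y_{v_0}$. By Shapiro's lemma it is then a sum of classes for $\Gamma'\cap W$, in each of which $\Phi$ is supported on one coset $y_{v_0}\in y_0W$. We treat these separately.

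The group $\Gamma'\cap W$ is free abelian, of rank independent of $j$. Triangulating a cube, we can represent the class by simplices whose vertices are products of distinct basis elements. Multiply these vertices by all the $\gamma_\varepsilon$. The spans of fewer than $n$ of the resulting vectors lie in hyperplanes $\Tr(\mu y)=0$, with $\mu\in F^*$, whose number is bounded independently of $j$. The proportion of cosets of $W$ in $\cO_{v_0}^*$ that meet a $\Q_{q_0}$-hyperplane tends to $0$ uniformly. So for large $j$ there is a coset $y_1W$ on which none of the forms $\Tr_{F_{v_0}/\Q_{q_0}}(\mu y)$ vanishes.

Choose a good $d\in F_+$, prime to $\ell$ if the cusp is standard, that is close to $y_0/y_1$ at $v_0$ and very large at the other primes above $q_0$. By compactness $\Tr(\mu y/d)\ne0$ on the support. Multiplying all vertices by $d$ gives the required cycle.
\end{proof}

For linearly independent $\bd$, write $x_i=\langle x,d_i\rangle$ and $y=\sum y_id_i$, and put
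\[ \omega_\bd(x,y)=\delta(\bd)\prod_{i=1}^n\big(\one_{x_i\ge0,\,y_i>0}-\one_{x_i<0,\,y_i<0}\big). \]
For dependent $\bd$ put $\omega_\bd=0$.

\begin{proposition}\label{p:explicit}
Let $Z=\sum\bd\otimes\phi\otimes f$ be in general position. Up to a sign that depends only on $n$, which we absorb into $f_Z$, the value of $f_Z$ on the specialized Tate object is
\begin{equation}\label{e:explicit}
\sum_{\mathrm{terms}}\ \sum_{x\in F}\ \sum_{y\in F}\omega_\bd(x,y)\,\Phi(x,y)\,t^{\langle x,y\rangle}.
\end{equation}
Here the sum over $y_i$ is an Abel sum when $x_i=0$.
\end{proposition}

\begin{proof}
Let $Y\subset A$ be closed and stable under $E_d$, with $d$ good. The points of $E_d$ act trivially on $H_Y^*(A,\cO_A)$, by the K\"unneth formula for $A\times E_d$. Therefore
\begin{equation}\label{e:acyclic}
\pr H_Y^*(A,\cO_A)=0.
\end{equation}

As $A$ is Cohen--Macaulay, its Cousin complex $(\mathcal C^\bullet,\partial)$ is a flasque resolution of $\cO_A$. For $\xi\in\pr\mathcal C^n$ put $\kappa(\emptyset)\xi=\xi$. We claim that for good $d_i$ there are unique elements $\kappa(d_1,\dots,d_j)\xi\in\pr\mathcal C^{n-j}$, supported on $Y=\operatorname{supp}\xi+\sum E_{d_i}$, with
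\[ \partial\,\kappa(d_1,\dots,d_j)\xi=\sum_{i}(-1)^{i-1}\kappa(d_1,\dots,\widehat{d_i},\dots,d_j)\xi. \]
By induction the right side is a cocycle supported on $Y$, so (\ref{e:acyclic}) gives existence. It also gives uniqueness, because $\dim Y\le j$ and so $Y$ supports no chain of degree $n-j-1$. By uniqueness $\kappa$ is linear in $\xi$ and compatible with the $\gamma^*$. It vanishes on dependent tuples.

Let $\mathcal C_Q^\bullet\subset\mathcal C^\bullet$ consist of the functions regular along $Q$ in degree $0$, and of the chains whose support misses $Q$ in positive degrees. Filter the Godement complex of $A$ by supports of codimension at least $j$ that miss $Q$, for $j\ge1$. The $j$th graded piece has cohomology $\mathcal C_Q^j$, in degree $j$ only; for $j=0$ this holds because $Q$ has a basis of affine neighborhoods. So the Godement complex is canonically quasi-isomorphic to $\mathcal C_Q^\bullet$, compatibly with the $\gamma^*$, and pullback along the zero section becomes evaluation of functions at $0$.

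The class $\xi$ of a term is supported at points $\zeta t^{-y}$, with $\zeta$ a torsion point of the torus and $\Phi(\cdot,y)\ne0$. By general position, $\kappa$ takes every face of $\bd$ into $\mathcal C_Q^\bullet$. The chains $\sum\pm(d_j,\dots,d_n)\otimes\kappa(d_1,\dots,d_j)\xi$, for $j=1,\dots,n$, then form the zigzag that computes (\ref{e:kr}). Thus $f_Z=\pm\sum(\kappa(\bd)\xi)(0)$.

It remains to find $\kappa(\bd)\xi$ for independent $\bd$. Consider
\[ \Psi(z)=\delta(\bd)\sum_y\Big(\sum_{x:\ x_1,\dots,x_n\ge0}\Phi(x,y)\,z^xt^{\langle x,y\rangle}\Big), \]
where the inner sum is read as a rational function of $z$. In type I, expand $f$ in the nontrivial additive characters of $\cO/\lambda$. Splitting the ranges of the $x_i$ and $y_i$ into arithmetic progressions writes $\Psi$ as a finite sum of monomials times products of $n$ Kronecker series
\[ \sum_{j\in\Z}\frac{w^j}{1-u\,\mathbf q^j}=\frac{\theta(uw)}{\theta(u)\theta(w)}\prod_{j\ge1}(1-\mathbf q^j)^2,\qquad\theta(u)=\prod_{j\ge0}(1-\mathbf q^ju)(1-\mathbf q^{j+1}/u). \]
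Here $\mathbf q$ is a power of $t$, $u$ is a monomial in $z$ and $t$, and $w=\zeta\mathbf q^s$ with $\zeta^\ell=1$ and $0\le s<1$. Since $d_i$ is good, $\zeta$ is primitive in type I and $s\ne0$ in type II. So $\theta(w)$ is a unit, and for $s=0$ the series is an Abel sum.

Hence $\Psi$ is a rational function on a product of Tate curves that covers $A$. It is invariant under the kernel of this isogeny, so it descends to $A$. It satisfies $\pr\Psi=\Psi$, and its poles lie on the divisors $Y_i=D+\sum_{j\ne i}E_{d_j}$, for some finite set $D\supset\operatorname{supp}\xi$.

The intersection of fewer than $n$ of the $Y_i$ is stable under some $E_{d_j}$. By (\ref{e:acyclic}), the \v Cech boundary map
\[ \pr H^0\Big(A-\bigcup Y_i,\cO_A\Big)\longrightarrow\pr H^n_{\bigcap Y_i}(A,\cO_A) \]
is therefore an isomorphism. It sends $\Psi$ to $\xi$, by the definition of $[\varphi]$. It sends $\kappa(\bd)\xi$ to $\pm\xi$, as one sees by taking $\partial$ along $Y_n$, $Y_n\cap Y_{n-1}$, and so on. So $\kappa(\bd)\xi=\pm\Psi$.

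Now put $z=1$ and expand in $t$. All $y_i$ are nonzero. For periodic $\varphi$, the expansion of $\sum_{x\ge0}\varphi(x)u^x$ at $u=\infty$ is $-\sum_{x<0}\varphi(x)u^x$. This gives (\ref{e:explicit}).
\end{proof}

\subsection{The $q$-expansions}

In (\ref{e:explicit}) the $|y_i|$ are bounded below on the support of $\Phi$, and $\langle x,y\rangle=\sum|x_i||y_i|$ whenever $\omega_\bd(x,y)\neq0$. So there are no negative exponents, and the constant term comes from $x=0$. At a cusp of type II it is therefore $0$. At a standard cusp it is
\[ \cE(Z):=\sum_{\mathrm{terms}}\delta(\bd)\sum_{y\in C(\bd)}\phi(y)f(y). \]
This does not depend on the representative in general position, because $f_Z$ does not. It is visibly independent of $b$ and natural in $\Lambda$. Comparing with (\ref{e:eis}) and using Lemma \ref{l:gp} for $\Gamma_+$ proves Theorem \ref{t:mod}(a).

Let $\Lambda$ be odd and let $c$ be a system. Put $\mathcal W_v=w_v\one_{\cO_v}$, and for $y\in\A^*$ put
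\[ \mathcal W(y)=\big(\mathcal W_\lambda(y_\lambda)-\ell\,\mathcal W_\lambda(y_\lambda/\varpi_\lambda)\big)\prod_{v\ne\lambda}\mathcal W_v(y_v). \]

\begin{proposition}\label{p:qexp}
For $Z=Z(c)\otimes\phi_\lambda$, the $q$-expansion of $\psi(b)f_Z$ at the standard cusp attached to $b$ is
\[ \psi(b)\,\cE(c)+\sum_{\nu\in F_+}\mathcal W(\nu b)\,q^\nu. \]
\end{proposition}

\begin{proof}
Let $a$ approach a vector $a_\infty\in\R_+^n$ for which $\Tr(a_\infty\,\cdot\,)$ is injective on $F$. The terms of (\ref{e:explicit}) with $x\ne0$ and bounded exponent involve finitely many $x$. For $a$ close to $a_\infty$ these have all $|x_i|$ bounded below, so finitely many $y$ occur. Hence the coefficient of $q^\nu$, for $\nu\ne0$, is the finite sum
\begin{equation}\label{e:anu}
\sum_{\mathrm{terms}}\ \sum_{xy=\nu}\omega_\bd(x,y)\Phi(x,y),
\end{equation}
with $\omega$ now formed using $a_\infty$.

Put $d_i'=\sign(x_i)d_i$. Then $\omega_\bd(x,y)=\delta(\bd')\one_{C(\bd')}(y)$. The $d_i'$ lie in an open half space, so $\omega$ satisfies the cocycle relation in $\bd$ as long as $y$ avoids the spans of $n-1$ vertices. Let $d^x$ be the vector $\gamma_\varepsilon d$ that has the same signs as $x$. This rule is $\Gamma$-equivariant. The prism homotopy between $\bd$ and $\bd^x$ involves only tuples in general position, for which all sums are finite as above. So we may replace $\bd$ by $\bd^x$ in (\ref{e:anu}).

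Now $\omega_{\bd^x}(x,y)=\delta(\bd^x)\one_{C(\bd^x)}(y)$ vanishes unless $y$ has the signs of $x$. So the coefficient is $0$ unless $\nu\in F_+$. For $\nu\in F_+$, grouping the terms by the signs of $x$ shows that it is the value on $\res Z$ of the $\Gamma_+$-cocycle
\[ \bd\longmapsto\delta(\bd)\sum_{y\in\overline C(\bd)}\Phi(\nu/y,y). \]
This cocycle factors through the map $\cS\to C_c(F_S^*,\Lambda)$, $\phi\mapsto\tilde\phi(\nu b/y,y)$.

Write $\mu=\nu b_v$. For $v\neq v_0$ the local component of this map is $\phi\mapsto\one_{\cO_v}(\mu)(\phi(y)-\phi(y/\mu))$. We have $c_v(y)-c_v(y/\mu)=\psi(\mu)^{-1}c_v(\mu)\psi(y)$. So the class of $z_{c_v}$ goes to $\psi(\mu)^{-1}\mathcal W_v(\mu)$ times the class of $\psi z_v^0$. The same is trivially true at $v_0$. By our choice of orientation and the signed fundamental domain, the coefficient of $q^\nu$ is
\[ \psi_S(\nu b)^{-1}\prod_{v\in S}\mathcal W_v(\nu b_v)\sum_y\psi_S(y)\phi_\lambda(y), \]
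where $y$ runs over the classes in $F_+/\Gamma_+$ such that $y$ and $\nu/y$ are $S$-integers. Since $\psi_S(y/\nu)$ is the Artin symbol of the prime-to-$S$ part of $(\nu/y)$, this equals $\psi(b)^{-1}\mathcal W(\nu b)$.
\end{proof}

\subsection{Lifting to characteristic zero}

\begin{proof}[Proof of Theorem \ref{t:mod}(b)]
Let $Z=Z(c)\otimes\phi_\lambda$. Then $f_Z$ depends on $\jmath_\lambda$ only through $Q$. Fix $b$, and fix the polarization module of the standard cusp attached to $b$. A polarization and $\iota$ determine $\jmath$ through the Weil pairing, normalized to agree with that cusp. So $\psi(b)f_Z$ is a function on $\cM\otimes\Lambda$, where $\cM/\Z_p$ is the moduli space of polarized pairs $(A,Q)$ with $\Gamma_{00}(N)$-structure \cite{DR}, and $N$ is a sufficiently divisible multiple of $p$ prime to $\ell$. In terms of $(A/Q,A[\lambda]/Q)$, the standard cusp is the cusp $\infty$ of level $\Gamma_0(\lambda)$. The cusps of type II are those represented by the matrices $d\,\mathrm w_\lambda$.

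Let $\overline\cM$ be the normalization in $\cM$ of the minimal compactification of level prime to $p$ \cite{Chai}. It is projective over $\Z_p$, and an even power of the Hodge line bundle $\underline\omega$ is ample on it. The union $\cM^*$ of $\cM$ and the cusps of types I and II is open in $\overline\cM$. Its special fiber is a compactified Igusa variety, and is open and closed in the ordinary locus. The completed local ring at such a cusp is the subring of $\Z_p[[q^\nu]]$ invariant under a group of units that permutes the monomials (\cite{Chai}, \cite[\S6]{AG}). Forming these invariants commutes with $\otimes\Lambda$. So $\psi(b)f_Z$ extends to $\cM^*\otimes\Lambda$ and vanishes along the cusps of type II.

Extend it by zero to the rest of the ordinary locus. A sufficiently divisible power of the Hasse invariant lifts canonically to $\Lambda$, with $q$-expansions equal to $1$. Multiplying by such a power gives a section of $\underline\omega^k\otimes\mathcal I$ on $\overline\cM\otimes\Lambda$, where $\mathcal I$ is the ideal of the cusps of type II. For $k$ large, Serre vanishing lifts it to $\overline\cM\otimes\widetilde\Lambda$.

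We have $\A^*=F_+F_S^*\prod_{v\notin S}\cO_v^*$. So for each $y\in\A^*$ we obtain a lift $g_y$ of $\psi(y)\cE(c)+\sum\mathcal W(\nu y)q^\nu$. Up to the action of $F_+$ there are finitely many such series, so one $N$ and one $k$ serve for all $y$.

By Chevalley's theorem \cite{Che} there is an open subgroup $\mathcal U\supset\cO_\lambda^*$ of $\prod_v\cO_v^*$, fixing $\psi$ and $\mathcal W$, such that every global unit in $\mathcal U$ is the square of a unit congruent to $1$ modulo $N$. Such squares fix each $g_y$. We may therefore choose $g_y$ on representatives of $\A^*/F_+\mathcal U$ and extend by equivariance. This family is the required form $g$.
\end{proof}

\section{A determinant of traces}\label{s:det}

Let $X$ be a finite set, let $v_0\in X$, and put $X'=X-\{v_0\}$. Let $\Pi$ be the free profinite product of groups $G_v$, for $v\in X$, and let $\Pi\to\cG$ be a surjection with kernel $\mathcal N$. Let $B$ be a finite commutative ring, or a finite-dimensional commutative algebra over a $p$-adic field. Suppose given a continuous representation $\rho\colon\cG\to\GL_2(B)$, and characters $\alpha_v,\beta_v\colon G_v\to B^*$ with $\alpha_v+\beta_v=\tr\rho$ on $G_v$. They define characters $\alpha,\beta$ of $\Pi$.

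Let $A_v\colon\Pi\to M_2(B)$ be the continuous map that equals $\rho-\beta$ on $G_v$, vanishes on the other factors, and satisfies
\[ A_v(\sigma\sigma')=A_v(\sigma)\beta(\sigma')+\rho(\sigma)A_v(\sigma'). \]
Then $\sum_vA_v=\rho-\beta$. Given $\bh=(h_i)_{i\in X'}$ with $h_i\in\mathcal N$, put $A_{iv}=A_v(h_i)$ and $s_i=1-\beta(h_i)$, so that
\begin{equation}\label{e:rowsum}
\sum_{v\in X}A_{iv}=s_i.
\end{equation}
Define
\[ \cD(\bh)=\sum_{J\subset X'}\ \prod_{i\in X'-J}(-s_i)\sum_{\varsigma\in\operatorname{Sym}(J)}\sign(\varsigma)\prod_{(i_1\dots i_j)}\tr(A_{i_1i_2}A_{i_2i_3}\cdots A_{i_ji_1}), \]
where the last product runs over the cycles of $\varsigma$.

Let $B_0\subset B$ be a compact subring containing the values of $\tr\rho$ and $\beta$. The rule defining $A_v$ makes sense with values in $B_0[[\Pi]]$. So $\cD(\bh)$ lies in $B_0$, depends only on $\tr\rho$ and $\beta$, and is compatible with continuous homomorphisms of $B_0$.

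\begin{lemma}\label{l:vanish}
Suppose that, for each $v$, any two rows of the matrices $(\rho-\beta)(\sigma)$ with $\sigma\in G_v$ have determinant $0$. Let $L$ be such a row for $G_u$, and let $L'$ be one for $G_{u'}$. Then $\cD(\bh)\det(L,L')=0$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the polynomial ring over $\Z$ in the $s_i$, the entries of row vectors $L_v$ and of column vectors $P_{iv}$, and two scalars $P,P'$. Grade it by $\Z^X$, giving $L_v$, $P_{iv}$, $P$, $P'$ the degrees $[v]$, $-[v]$, $-[u]$, $-[u']$. The part $\mathcal P_0$ of degree $0$ is a tensor product of Segre rings. It is generated by the $s_i$ and the entries of $P_{iv}L_v$, $PL_u$ and $P'L_{u'}$, and the only relations are the $2\times2$ minors for each $v$.

The rows of $A_{iv}$ lie in the span of the rows in the hypothesis. So there is a homomorphism $\mathcal P_0\to B$ sending these generators to $s_i$, $A_{iv}$, $L$ and $L'$. The relations (\ref{e:rowsum}) have degree $0$. It therefore suffices to prove the identity in $\mathcal P$ modulo these relations.

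Consider the $X'\times X$ matrix $M_{iv}=L_iP_{iv}-s_i\one_{i=v}$, and let $\Delta_v$ be its signed maximal minors. Expanding in cycles gives $\Delta_{v_0}=\cD(\bh)$. By (\ref{e:rowsum}) we have $\sum_vM_{iv}L_v=0$, so Cramer's rule gives $\Delta_vL_{v'}=\Delta_{v'}L_v$. Hence
\[ \Delta_{v_0}L_u\otimes L_{u'}=\Delta_uL_{v_0}\otimes L_{u'}=\Delta_{u'}L_{v_0}\otimes L_u=\Delta_{v_0}L_{u'}\otimes L_u, \]
and so $\Delta_{v_0}\det(L_u,L_{u'})=0$.
\end{proof}

From now on, a crossed homomorphism on $G_v$ is extended to the crossed homomorphism on $\Pi$ that vanishes on the other factors.

\begin{lemma}\label{l:diag}
Let $\rho=\chi_1\oplus\chi_2$ and $\chi=\chi_1/\chi_2$. Suppose that $\alpha_{v_0}=\chi_1$, and that $(\alpha_v-\chi_1)(\sigma)\cdot(\alpha_v-\chi_2)(\sigma')=0$ for all $v$ and all $\sigma,\sigma'\in G_v$. Then $k_v=\alpha_v/\chi_2-1$ is a crossed homomorphism for $\chi$, and
\[ \cD(\bh)=\det\big(k_v(h_i)\big)_{i,v\in X'}. \]
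Moreover, $\cD(\bh)$ is killed by the values of $\alpha/\beta-\chi$.
\end{lemma}

\begin{proof}
Let $I_v$ and $I_v'$ be the ideals generated by the values of $\alpha_v-\chi_1$ and of $\alpha_v-\chi_2$. Then $I_vI_v'=0$, which gives the first claim, and $I_{v_0}=0$. Write $A_{iv}=\operatorname{diag}(a_{iv},b_{iv})$. Then $a_{iv}\in I_v'$ and $b_{iv}\in I_v$. Each cycle in the definition of $\cD$ contributes a product of $a$'s plus a product of $b$'s, so
\[ \cD(\bh)=\sum_{J\subset X'}\det(a_{iv})_{i,v\in J}\cdot\det(b_{iv}-s_i\one_{i=v})_{i,v\in X'-J}. \]
The first factor kills $\sum_{v\in J}I_v$. Modulo this ideal, the rows of the second matrix sum to $0$ by (\ref{e:rowsum}). So only $J=X'$ contributes, and $\cD(\bh)=\det(a_{iv})$.

The ideal $\prod_{v\in X'}I_v'$ kills $I=\sum_vI_v$, and modulo $I$ we have $\alpha=\chi_1$ and $\beta=\chi_2$. Hence $a_{iv}\equiv k_v(h_i)$ modulo $I_v'I$, and both remaining claims follow.
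\end{proof}

\section{The formula as a determinant}\label{s:hecke}

We keep the assumptions of \S\ref{s:const}. From now on $X$ is a finite set of primes with $S\subset X$ and $\lambda\notin X$, and $G_v$ is the absolute Galois group of $F_v$. We embed $G_v$ in $G_F$, compatibly with $\mathfrak P_i$ when $v=\fp_i$. By local class field theory each $c_v$ is a crossed homomorphism on $G_v$, and hence on $\Pi$.

\begin{theorem}\label{t:det}
Let $\Lambda$ be odd and let $c$ be a system. For every sufficiently large $X$ there is a Galois extension $L/F$, containing the maximal abelian pro-$p$ extension of $H$ unramified outside $X\cup\{\lambda\}$, with the following properties. The map $\Pi\to\cG=\Gal(L/F)$ is surjective, and there are finitely many $y_j\in\Z_p[G]$ and $\bh_j\in\mathcal N^{X'}$ such that
\[ \cE(c)=\sum_jy_j\det\big(c_v(h_{j,i})\big)_{i,v\in X'}. \]
\end{theorem}

The arithmetic input is the strong Brumer--Stark theorem, in the following form.

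\begin{theorem}[\cite{DKSW}, \cite{DKS}]\label{t:sbs}
Let $K/F$ be a finite abelian CM extension unramified outside $\Sigma=X\cup R_\infty$, with complex conjugation $\tau$, and let $\Omega=\Z_p[\Gal(K/F)]/(1+\tau)$. Let $M$ be an $\Omega$-module generated by elements $m_v$, for $v\in\Sigma$, with $m_{v_0}=0$. Suppose that there is a continuous cocycle $G_F\to M$, unramified outside $\Sigma\cup\{\lambda\}$, whose restriction to $G_v$ is $\sigma\mapsto(\sigma-1)m_v$ for each $v\in\Sigma$. Then $\Theta_{\Sigma,T}(K/F)\in\Fitt_\Omega(M)$.
\end{theorem}

Indeed, the cocycle is tame at $\lambda$ because $p\neq\ell$. Such data give a surjection onto $M$ from the Ritter--Weiss module $\nabla_\Sigma^T(K)$ (\cite[\S2.1]{DKSW}; see also \cite[Appendix A]{DK1}). The Fitting ideal of $\nabla_\Sigma^T(K)\otimes\Omega$ is generated by $\Theta_{\Sigma,T}(K/F)$, by \cite[Theorem 1]{DKS}; see also \cite[Remark 1.4]{DKSW}.

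\subsection{The Hecke algebra}

Let $g$ be the form of Theorem \ref{t:mod}(b). It lies in the span of finitely many irreducible automorphic representations $\pi$, cuspidal or Eisenstein. Each has a representation $\rho_\pi\colon G_F\to\GL_2(\overline\Q_p)$ in which the trace of Frobenius at $\fq$ is the eigenvalue of $T_\fq$. If $\pi$ is cuspidal, then $\rho_\pi$ is irreducible. Otherwise $\rho_\pi=\chi_1\oplus\chi_2$ and $\chi_2=\chi_1\eta\chi_{\rm cyc}^{k-1}$, where $\chi_1$ and $\eta$ have finite order.

Choose a finite Galois extension $H_1/F$ containing $H$ over which every $\rho_\pi$ has pro-$p$ image. Take $X$ so large that:
\begin{itemize}
\item $g$ and $H_1$ are unramified at the primes outside $X\cup\{\lambda\}$;
\item every conjugacy class of $\Gal(H_1/F)$ is the Frobenius class of a prime in $X$;
\item the primes above $X$ generate the ray class group of $H_1$ modulo $\lambda$.
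\end{itemize}
Let $L$ be the maximal pro-$p$ extension of $H_1$ unramified outside $X\cup\{\lambda\}$. Every $\rho_\pi$ factors through $\cG=\Gal(L/F)$.

The image of $\Pi$ surjects onto $\Gal(H_1/F)$, since it meets every conjugacy class. Its intersection with $\Gal(L/H_1)$ therefore maps onto a $\Gal(H_1/F)$-stable subgroup of the Frattini quotient. That subgroup contains all decomposition groups above $X$, so it is everything. Thus $\Pi\to\cG$ is surjective.

For $v\in X$ and $0\neq x\in\cO_v$, Hida's operator $\mathbf U(x)$ satisfies $a(y,\mathbf U(x)g)=a(xy,g)$ for integral $y$, and $a_0(y,\mathbf U(x)g)=a_0(xy,g)$. Let $e=\lim_j\prod_{v\in X}\mathbf U(\varpi_v)^{j!}$. The functions $a_0(\cdot,g)$ and $w_v$ factor through finite groups. The Hecke operators away from $\lambda$ have upper triangular coset representatives, so they preserve smoothed forms. Hence $eg$ also satisfies Theorem \ref{t:mod}(b), and we replace $g$ by $eg$.

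Let $\mathcal V$ be the image of $e$ on the forms in $\bigoplus\pi$ of a fixed level, namely $\Gamma_0(\lambda)$ at $\lambda$ and upper unipotent modulo a high power of each $v\in X$. Let $\T$ be the $\Z_p$-algebra of endomorphisms of $\mathcal V$ generated by the $\mathbf U(x)$ and the $T_\fq$ for $\fq\notin X\cup\{\lambda\}$. It is finite over $\Z_p$. The operators $\mathbf U$ define characters $\alpha_v\colon G_v\to\T^*$. By the Chebotarev theorem, the traces of the $\rho_\pi$ define a continuous map $\tr\rho\colon\cG\to\T$. Put $\beta_v=\tr\rho-\alpha_v$.

We use local-global compatibility in the following form (\cite{Car} and \cite{Tay} for $v\nmid p$; \cite{Wil} and \cite{Hid} for $v\mid p$).
\begin{itemize}
\item Every eigencharacter of $\alpha_v$ on $\pi\cap\mathcal V$ is a quotient of $\rho_\pi|_{G_v}$. If $v\mid p$, it has finite order on inertia and the other constituent does not.
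\item The action of $\alpha_v$ is semisimple, unless $v\nmid p$ and $\pi_v$ is the principal series of two equal characters $\mu$. In that case $\alpha_v=\mu(1+\varepsilon\ord_v)$ and $\rho_\pi|_{G_v}=\mu(1+N\ord_v)$, with $\varepsilon^2=0$ and $N^2=0$.
\end{itemize}
In the exceptional case $\rho-\beta_v=\mu\ord_v\cdot(N+\varepsilon)$ and $\det(N+\varepsilon)=0$. So in all cases $\beta_v$ is a character, and the hypothesis of Lemma \ref{l:vanish} holds on each generalized eigenspace $\mathcal V_\fm$ of $\T$. In particular we have elements $\cD(\bh)\in\T$.

Call $\fm$ \textbf{principal} if $\pi$ is Eisenstein and $\alpha_v=\chi_1$ on $\mathcal V_\fm$ for every $v\in X$. Write $g=\sum g_\fm$.

\begin{lemma}\label{l:principal}
If $\fm$ is not principal, then $a_0(1,g_\fm)=0$ and every $\cD(\bh)$ kills $\mathcal V_\fm$. If $\fm$ is principal, then
\[ a_0(1,g_\fm)=2^{-n}(1-\eta(\lambda)\ell^k)L_X(\eta,1-k)\cdot a(1,g_\fm). \]
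\end{lemma}

\begin{proof}
Suppose that $\cD(\bh)\ne0$ on $\mathcal V_\fm$. By Lemma \ref{l:vanish}, over the residue field the rows of all the $(\rho_\pi-\beta_v)(\sigma)$ are proportional. So these matrices kill a common vector. As the $G_v$ generate $\cG$, this vector spans a subrepresentation whose character restricts to $\beta_v$ for every $v$. Thus $\pi$ is Eisenstein, and a prime above $p$ shows that the character is $\chi_2$. So $\fm$ is principal.

For a form in an Eisenstein representation, $a_0(y)$ is a multiple of $\chi_1(y)$. Hence $a_0$ vanishes on $\mathcal V_\fm$ unless $\fm$ is principal.

If $\fm$ is principal, then $\mathcal V_\fm$ is spanned by a form $E$ and its shift $E'$, where $a(y,E')=a(y/\varpi_\lambda,E)$. Here $E$ is the twist by $\chi_1$ of the Eisenstein series whose coefficient at $\mathfrak n$ is $\sum\eta(\fa)\N\fa^{k-1}$, summed over $\fa\mid\mathfrak n$ prime to $X$. We have $a(1,E)=1$ and $a_0(1,E)=2^{-n}L_X(\eta,1-k)$ by \cite{DR}. The constant terms of $E'$ at $1$ and at $\mathrm w_\lambda$ are those of $E$ multiplied by $\chi_1(\lambda)^{-1}$ and by $(\ell\chi_2(\lambda))^{-1}$. Since $g_\fm$ is smoothed, it is a multiple of $E-\ell\chi_2(\lambda)E'$, and the formula follows.
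\end{proof}

\subsection{Computing the constant term}

\begin{proof}[Proof of Theorem \ref{t:det}]
Fix a large integer $m_1$. The characters $\chi=\chi_1/\chi_2$ of the principal $\fm$ are totally odd and unramified outside $\Sigma$. Let $K\subset L$ be a field as in Theorem \ref{t:sbs} through which $\psi\colon\cG\to\Lambda^*$ and all these characters modulo $p^{m_1}$ factor. Let $\partial_v\colon\Pi\to\Omega$ be the crossed homomorphism given by $\sigma\mapsto\sigma-1$ on $G_v$.

Let $M_0$ be the $\Omega$-module with generators $m_v$, for $v\in X'$, and relations $\sum_v\partial_v(h)m_v=0$, for $h\in\mathcal N$. Then $z=\sum_v\partial_v\,m_v$ is a cocycle on $\cG$. Form $M$ by adjoining, for each real place $v$, a generator $m_v$ and the relation $z(\sigma)=-2m_v$, where $\sigma$ generates $G_v$. Each new generator occurs in one relation only, so $\Fitt M=2^n\Fitt M_0$. By Theorem \ref{t:sbs} there are $y_j\in\Z_p[\Pi]$ and $\bh_j\in\mathcal N^{X'}$ with
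\begin{equation}\label{e:fitt}
2^{-n}\Theta_{\Sigma,T}(K/F)=\sum_jy_j\det\big(\partial_v(h_{j,i})\big)\quad\text{in }\Omega.
\end{equation}
Define
\[ \mathbf t=\sum_j(\alpha/\beta)(y_j)\,\cD(\bh_j)\in\T. \]
We compute $a(1,\mathbf tg)$ in two ways.

On a principal $\mathcal V_\fm$, Lemma \ref{l:diag} and (\ref{e:fitt}) show that $2^n\mathbf t$ acts by a scalar congruent to $\chi(\Theta_{\Sigma,T}(K/F))$ modulo $p^{m_1}$. By the congruences of Deligne--Ribet \cite{DR}, this is congruent to $(1-\eta(\lambda)\ell^k)L_X(\eta,1-k)$. The numbers $a(1,g_\fm)$ do not depend on $m_1$. So for $m_1$ large, Lemma \ref{l:principal} gives
\begin{equation}\label{e:first}
a(1,\mathbf tg)=a_0(1,g)=\cE(c)\quad\text{in }\Lambda.
\end{equation}

For the second computation, let $w=\prod_{v\in X}w_v$, a function on $\prod_{v\in X}F_v^*$. Let $B$ be the finite $\Lambda$-algebra generated by the translations, acting on the span of the translates of $w$. Give $B$ the representation $\psi\oplus1$, and let $\alpha_v$ be translation. For integral $x,y\in\prod_{v\in X}F_v^*$ and $\sigma_1,\dots,\sigma_j\in\cG$, the coefficient
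\[ a\big(y,\ \mathbf U(x)\tr\rho(\sigma_1)\cdots\tr\rho(\sigma_j)\,g\big) \]
lies in $\widetilde\Lambda$ and reduces to $w(xy)\prod_i(1+\psi(\sigma_i))$. This is Theorem \ref{t:mod}(b) when the $\sigma_i$ are Frobenius elements of distinct primes, and it follows in general by continuity. These monomials span $\T$. So there is a homomorphism $\T\to B$, respecting $\tr\rho$ and the $\alpha_v$, such that $a(y,t'g)$ reduces to $(t'w)(y)$ for all $t'\in\T$.

By (\ref{e:w}), Lemma \ref{l:diag} applies to $B$ with $\chi_1=\psi$ and $\chi_2=1$, and $k_v(\sigma)w_v=c_v(\sigma)\psi$. Hence
\[ a(1,\mathbf tg)=(\mathbf tw)(1)=\sum_j\psi(y_j)\det\big(c_v(h_{j,i})\big)\quad\text{in }\Lambda. \]
Comparing with (\ref{e:first}) proves the theorem.
\end{proof}

\section{Equality with the Rubin--Stark element}\label{s:proof}

To prove Theorem \ref{t:main} we may work at one prime $p$ at a time. We put $U_p=U\otimes\Z_p$, and take the $c_i$ to have values in $\Z/p^m$. Until \S\ref{s:ell} we assume that $p\ne\ell$. Let $\Lambda_m$ be the largest odd quotient of $(\Z/p^m)[G]$.

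\subsection{The case $R\ne R_\infty$}

\begin{proposition}\label{p:ram}
Suppose that $R$ contains a finite prime $v_0$. Let $\ba\in\Z[G]$ satisfy $\tau_v\ba=-\ba$ for all $v\in R_\infty$, so that $\ba$ defines a map $\Lambda_m\to(\Z/p^m)[G]$. Then $2^{-n}\ba\epsilon\in\bigcap^rU_p$ and
\[ \ba\,\cE(c)=\bc(2^{-n}\ba\epsilon). \]
\end{proposition}

Take $\ba=\prod_{v\mid\infty}(1-\tau_v)$. Then $2^{-n}\ba\epsilon=\epsilon$, while $\ba\,\cE(c)=\Theta(c)$ by (\ref{e:norm}) and Theorem \ref{t:mod}(a). So the proposition proves Theorem \ref{t:main} at $p$ when $R\ne R_\infty$.

\begin{proof}
Let $m'\ge m$. Apply Theorem \ref{t:det} to the ring $\Lambda_m\times\Lambda_{m'}$ and the system $(c,c^0)$. Let $\mathcal J$ be the product of the pro-$p$ completions of the $H_w^*$, for $w$ above $X$. An element of $U$ that is locally a $p^{j+1}$th power almost everywhere is a $p^j$th power in $H$. So the kernels of the maps $U_p\to\mathcal J$ have trivial intersection as $X$ grows. By compactness we may assume that the kernel lies in $|G|p^{m'}U_p$.

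Let $P$ be the free $\Z_p[G]$-module on the elements $h_{j,i}$. Let $\Pi_H$ be the kernel of $\Pi\to G$. There is a $G$-map $P\to\Pi_H^{\rm ab}\otimes\Z_p$, and every crossed homomorphism on $\Pi$ with values in a $\Z_p[G]$-module induces a $G$-linear map on $P$. For $v\notin V$ we regard $c_v^0$ as taking values in $\Z_p[G]$. Let $P_0\subset P$ be the common kernel of the $c_v^0$ for $v\in X'-V$. Contracting with these functionals, define
\[ x=\pm\sum_jy_j\Big(\bigwedge_{v\in X'-V}c_v^0\Big)\Big(\bigwedge_{i\in X'}h_{j,i}\Big)\in\bigwedge\nolimits^rP. \]
The sign is chosen so that Theorem \ref{t:det} reads
\begin{equation}\label{e:x}
\cE(c)=(c_{\fp_1}\wedge\dots\wedge c_{\fp_r})(x)\ \text{ in }\Lambda_m,\qquad \cE(c^0)=(c^0_{\fp_1}\wedge\dots\wedge c^0_{\fp_r})(x)\ \text{ in }\Lambda_{m'}.
\end{equation}
A further contraction with any of the same functionals kills $x$, so $x\in\Q_p\otimes\bigwedge^rP_0$. Functionals on $P_0$ extend to $P$, as $P/P_0$ is torsion free. Hence $x\in\bigcap^rP_0$.

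Let $\partial_v$ now take values in $\Z_p[G]$. We have $\partial_v=c_v^0$ for $v\in R$ and $\partial_v=(1-\sigma_v^{-1})c_v^0$ otherwise. Also $\sum_{v\in X}\partial_v=0$ on $P$. It follows that every $\partial_v$ vanishes on $P_0$.

It also follows that $e_R\ba x=\ba x$. Indeed, let $\chi$ be a totally odd character that is trivial on $G_v$ for some $v\in R$. The $\chi$-components of the functionals defining $x$ are then linearly dependent. If $v\ne v_0$, one of them is $0$. If $v=v_0$, the relation $\sum\partial_u=0$ is a dependence, and it is nontrivial because $\chi\ne1$. So the $\chi$-component of $x$ vanishes.

The Mayer--Vietoris sequence of the free product and local class field theory give an exact sequence
\[ 0\longrightarrow\mathcal J\longrightarrow\Pi_H^{\rm ab}\otimes\Z_p\xrightarrow{(\partial_v)}\Z_p[G]^X. \]
So we obtain a map $P_0\to\mathcal J$. The $h_{j,i}$ are trivial in $\cG$. Hence the image of $P_0$ has trivial Artin symbol in the maximal abelian pro-$p$ extension of $H$ unramified outside $X\cup\{\lambda\}$. By global class field theory it lies in the image of the $p$-completed group of $X$-units congruent to $1$ modulo $\lambda$. For $v\notin R\cup V$, the vanishing of $c_v^0$ says that the valuations above $v$ vanish. So the image of $P_0$ lies in the image of $U_p$.

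This gives a $G$-map $P_0\to U_p/|G|p^{m'}$. Since $|G|$ kills $\operatorname{Ext}^1_{\Z_p[G]}(P_0,U_p)$, its reduction modulo $p^{m'}$ lifts to a $G$-map $\varphi\colon P_0\to U_p$. By construction $\bc_i\circ\varphi=c_{\fp_i}$, and the same holds modulo $p^{m'}$ for the valuations.

Put $\epsilon'=\ba\varphi(x)\in\bigcap^rU_p$. Then $e_R\epsilon'=\epsilon'$. By (\ref{e:norm}), Theorem \ref{t:mod}(a) and Lemma \ref{l:compare}, we have $2^n\cE(c^0)=\Theta_{R,T}$ in $\Lambda_{m'}$. So (\ref{e:x}) gives
\[ \bc(\epsilon')=\ba\,\cE(c),\qquad\mathbf{ord}(2^n\epsilon'-\ba\epsilon)\equiv0\pmod{p^{m'}}. \]
The map $\mathbf{ord}$ is injective on the $e_R$-component, a finite-dimensional space that does not depend on $m'$. Therefore $\epsilon'$ tends to $2^{-n}\ba\epsilon$ as $m'\to\infty$. Both assertions follow.
\end{proof}

\subsection{The case $R=R_\infty$}

Here $H/F$ is unramified at all finite primes, so the product formula for $-1$ gives $\prod_v\tau_v=1$. In particular $n$ is even. Put $\ba=\prod_{v\ne\infty_1}(1-\tau_v)$. It satisfies the hypothesis of Proposition \ref{p:ram}, and $2^{-n}\ba$ acts on $\epsilon$ as $1/2$.

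Fix $S$, containing the primes above $p$, and form $\Xi$ with $\Lambda=(\Z/p^m)[G]$. Thus $\Theta(c)=\Xi(\phi_\lambda)$. By (\ref{e:equiv}), every $\tau_v$ with $v\ne\infty_1$ acts on $\Theta(c)$ by $-1$, and hence so does $\tau_{\infty_1}$.

Choose primes $\fq_1,\fq_2\notin S$, not dividing $\ell$, with $\sigma_{\fq_1}=\tau_v$ for some $v\neq\infty_1$ and $\sigma_{\fq_2}=\sigma_\lambda$. Let $j\ge m$ be large. Adjoin to $H$ the group $\mu_{4p^j}$, the $p^j$th roots of $U$, and the square roots of the $(S\cup\{\fq_1,\fq_2,\lambda\})$-units of $F$. Let $\fr$ be a large prime of $F$ of degree one whose Frobenius in this field is a complex conjugation above $\infty_1$. Then $\N\fr\equiv-1\pmod{4p^j}$, and one of these units of $F$ is a square modulo $\fr$ exactly when it is positive at $\infty_1$.

Let $\one_\square$ be the characteristic function of the squares in $\cO_\fr^*$, and put
\[ f_\fr=\one_\square-\tfrac{\N\fr-1}{2}\,\one_{\fr\cO_\fr}\in\cF_\fr,\qquad\text{so that}\quad f_\fr(y)+f_\fr(-y)=\phi_\fr(y). \]
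The Abel sums defining $\Xi(\phi_\lambda\otimes f_\fr)$ may be regarded as smoothed at $\lambda$ or at $\fr$. Applying (\ref{e:equiv}) in these two ways, we get
\[ \Xi(\phi_\lambda\otimes\one_\square)-\Theta(c)=\Xi(\phi_\lambda\otimes f_\fr)=(1-\ell\sigma_\lambda^{-1})\,\Xi(f_\fr). \]
By (\ref{e:equiv}) again, $\sigma_{\fq_1}$ acts on $\Xi(f_\fr)$ by $-1$, and $(1-\sigma_{\fq_i}^{-1})\Xi(f_\fr)=\Xi(f_\fr\otimes\one_{\cO_{\fq_i}^*})$. Therefore
\begin{equation}\label{e:three}
\Theta(c)=\Xi(\phi_\lambda\otimes\one_\square)-\tfrac{1-\ell}2\,\Xi(f_\fr\otimes\one_{\cO_{\fq_1}^*})-\ell\,\Xi(f_\fr\otimes\one_{\cO_{\fq_2}^*}).
\end{equation}

Each of these three values of $\Xi$ has the form $\Eis(f\cdot\res Z(c))$ for a larger set $R$. For the first, add $v_0=\fr$ to $R$ and $S$. Take $f$ to be $\phi_\lambda$ times the characteristic function of $a^\Z(\cO_\fr^*)^2$, where $a$ is a totally positive generator of $\fr$ in the $S$-integers. For the other two, add $v_0=\fq_i$, replace $\lambda$ by $\fr$, and take $f=f_\fr$. In each case $f$ is fixed by the elements of $\Gamma$ that are positive at $\infty_1$. So $\N f$ is $\ba\phi_\lambda$ in the first case and $\ba\phi_\fr$ in the others. By (\ref{e:norm}) and Theorem \ref{t:mod}(a), each value is $\ba\,\cE(c)$ for the new data, and Proposition \ref{p:ram} applies.

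In the first case the new Rubin--Stark element is $(1-\tau_{\infty_1})\epsilon=2\epsilon$. As $U$ is saturated in the larger unit group, we obtain $\epsilon\in\bigcap^rU_p$ and $\Xi(\phi_\lambda\otimes\one_\square)=\bc(\epsilon)$.

In the other two cases the value is $\bc(\epsilon_i)$, formed with units congruent to $1$ modulo $\fr$, where
\[ \epsilon_i=\tfrac12(1+\N\fr)(1-\sigma_{\fq_i}^{-1})(1-\ell\sigma_\lambda^{-1})^{-1}\epsilon. \]
Let $U'\subset U_p$ be the kernel of reduction modulo $\fr$. The residue fields of $H$ above $\fr$ have $\N\fr^2$ elements, and the elements of $U$ are $p^j$th powers in them. So $U_p/U'$ is killed by $N=2(1+\N\fr)/p^j$. Its Pontryagin dual is a cyclic $\Z_p[G]$-module, being a quotient of the dual of $(\cO_H/\fr)^*$.

Thus $\Hom_G(U',\Z_p[G])$ is generated by the functionals on $U_p$ and one more functional, which is $N^{-1}$ times a functional on $U_p$. It follows that $N\bigcap^rU_p\subset\bigcap^rU'$. Now $\epsilon_i$ is $Np^j$ times an element that depends on neither $j$ nor $\fr$. For large $j$ we get $\epsilon_i\in p^m\bigcap^rU'$, and so $\bc(\epsilon_i)=0$. Equation (\ref{e:three}) becomes $\Theta(c)=\bc(\epsilon)$.

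\subsection{The case $p=\ell$}\label{s:ell}

Since $\lambda$ is unramified in $H$ and $n<\ell-1$, the field $H$ does not contain $\mu_\ell$. So there is a large prime $\lambda'$ of degree one that splits completely in $H$ and has $\N\lambda'\not\equiv1\pmod\ell$. Both $\delta_\lambda=1-\ell\sigma_\lambda^{-1}$ and $\delta_{\lambda'}=1-\N\lambda'$ are units of $\Z_\ell[G]$.

Use a prime to mark the objects attached to $T=\{\lambda'\}$. By (\ref{e:equiv}),
\[ \delta_{\lambda'}\Theta(c)=\Xi(\phi_\lambda\otimes\phi_{\lambda'})=\delta_\lambda\Theta'(c), \]
and by definition $\delta_{\lambda'}\epsilon=\delta_\lambda\epsilon'$. The group $U\cap U'$ has index prime to $\ell$ in $U$ and in $U'$, so $U_\ell=U'_\ell$. We have already proved the theorem for $\lambda'$ at the prime $\ell$, and it follows for $\lambda$. This completes the proof of Theorem \ref{t:main}, and with it that of Theorem \ref{t:one}. \qed

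\end{document}
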